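\documentclass[a4paper,10pt]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\operatorname{div}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\pv}{\operatorname{p.v.}\!}
\newcommand{\mean}[1]{\langle #1\rangle_B}
\newcommand{\step}[2]{\medskip\noindent #1. {\it #2}}

\title{Equilibrium analysis of a rigid sphere in pipe flow:\\ a proof of the Segr\'e--Silberberg effect}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a rigid sphere carried by Poiseuille flow through a circular pipe, the fluid being governed by the full three-dimensional Navier--Stokes equations. Segr\'e and Silberberg observed in 1961 that such spheres gather on an annulus between the axis and the wall. We prove that an off-axis equilibrium exists whenever the Reynolds number and the radius of the sphere lie below two fixed thresholds. We also prove that the lift points away from the axis near the axis, and away from the wall near the wall. The proof writes the lift as a bulk integral against an adjoint Stokes flow, finds its limit for small spheres with an error estimate, and determines the sign of this limit analytically. No numerical computation is used.
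\end{abstract}

\section{Introduction}

Segr\'e and Silberberg \cite{SS} found that neutrally buoyant spheres suspended in laminar pipe flow drift across the streamlines and collect at about $0.6$ radii from the axis. This effect is now the basis of inertial microfluidics \cite{DiCarlo}. It is caused by the nonlinear term of the Navier--Stokes equations, since the reversibility of Stokes flow forbids any lateral force on a sphere \cite{Bretherton}.

The effect has a well developed formal theory. Expansions in the Reynolds number and in the size of the particle were given in \cite{CoxBrenner,HoLeal,VasseurCox,CoxHsu}, and matched asymptotics in \cite{SchonbergHinch}. The circular pipe is treated in \cite{IshiiHasimoto,Matas}. These works do not bound the remainders, and they locate the equilibria by evaluating integrals or solving differential equations numerically. Rigorous results concern other configurations: a disc in a planar channel, with the lift evaluated numerically \cite{GaldiHeuveline}, or bodies held by springs \cite{BGG,BHPS}. In their discussion of the Segr\'e--Silberberg effect, the authors of \cite{BHPS} record that the full nonlinear problem is open. We know of no proof that a free sphere in a pipe has an equilibrium off the axis.

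In this paper we give such a proof. We take a pipe of radius one, a Reynolds number $\lambda>0$, and a sphere of radius $\eps$ whose centre is at distance $b$ from the axis. The sphere translates along the pipe and rotates freely, and $L(b)$ denotes the outward force, or {\it lift}, that the fluid exerts on it. The equilibria are the solutions of
\begin{equation}\label{eq:equil}
L(b)=0.
\end{equation}
Our main result, Theorem \ref{T:main}, provides $0<b_1<b_2<1$ such that, for all small $\eps$ and $\lambda$, the lift is positive on $(0,b_1]$, is negative at $b_2$, and vanishes at some point in between. No relation between $\eps$ and $\lambda$ is required.

The strategy comes from the analysis of a hinged leaflet by Beir\~ao da Veiga, Canuto, Nochetto and Vacca \cite{BCNV}. They regard the torque as a function of position and write it as a bulk integral by means of an adjoint Stokes problem. They differentiate this integral along rigid motions, pass to the limit of zero thickness, and conclude with the intermediate value theorem. In \cite{BCNV} the change of sign is supplied by a spring. Here it has to come from the fluid. This leads to the following three issues.

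\begin{itemize}
\item {\it Structure of $L(b)$.} The bulk form of the lift gives smoothness in $b$ and, together with duality estimates, the expansion
\[
L(b)=40\pi^2\lambda\eps^4\,bJ(b)+O\big(\lambda\eps^4(\eps^{1/2}+\lambda|b|)\big).
\]
The function $J$ depends only on the Stokes Green tensor of the empty pipe. At a formal level, the bulk form and the leading term go back to the reciprocal theorem computations of \cite{CoxBrenner,HoLeal}. Our contribution is the error estimate.

\item {\it Sign on the axis.} We prove that $J(0)>0$. Long waves push the sphere inwards and short waves push it outwards, so the sign does not follow from a pointwise inequality. We compute the contribution of each wavenumber in closed form and reduce the question to a polynomial inequality with small integer coefficients.

\item {\it Sign near the wall.} We prove that $J(b)\to-11/(192\pi)$ as $b\to1$. The value agrees with the one found by Cox and Hsu \cite{CoxHsu} for a plane wall.
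\end{itemize}

Section \ref{S:problem} states the problem and its variational formulation. Section \ref{S:lift} studies the lift as a function of $b$ and $\eps$, and Section \ref{S:sign} determines the two signs of $J$. Section \ref{S:solv} solves \eqref{eq:equil}.

\section{Problem definition and governing equations}\label{S:problem}

Let $\Omega=\{x\in\R^3:x_1^2+x_2^2<1\}$ and let $Ue_3$, with $U=1-x_1^2-x_2^2$, be the Poiseuille flow. The sphere $B$ has radius $\eps$ and centre $o=(b,0,0)$. We write $y=x-o$ and $r=|y|$. We fix $\delta\in(0,1)$ and assume
\[
|b|\le1-\delta,\qquad 0<\eps\le\delta/8 .
\]
In Sections \ref{S:problem} and \ref{S:lift}, the constants in $\lesssim$ and $O(\cdot)$ depend only on $\delta$. We denote by $(\cdot,\cdot)$ and $\|\cdot\|$ the inner product and norm of $L^2(\Omega)$, by $\mean{\cdot}$ the mean over $B$, and by $\nabla^s$ the symmetric gradient.

\subsection{Fluid equations}

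Suppose that the sphere translates with velocity $\xi e_3$ and spins with angular velocity $\omega$. We seek a flow that travels with it, that is, a velocity of the form $v(x-\xi te_3)$. With $T=2\nabla^sv-pI$, the Navier--Stokes equations become
\begin{equation}\label{eq:NS}
\left\{
\begin{aligned}
\lambda\big((v-\xi e_3)\cdot\nabla\big)v&=\dd T,\quad \dd v=0&&\text{in }\Omega\setminus\overline B,\\
v&=0&&\text{on }\partial\Omega,\\
v&=\xi e_3+\omega\times y&&\text{on }\partial B .
\end{aligned}\right.
\end{equation}
We extend $v$ rigidly to $B$ and require $u:=v-Ue_3\in H^1(\Omega)^3$, so that $v$ tends to the Poiseuille flow at both ends of the pipe.

\subsection{Structure and equilibrium equations}

If $n$ is the outer normal of $B$, the force and torque on the sphere are
\[
F=\int_{\partial B}Tn,\qquad M=\int_{\partial B}y\times Tn .
\]
The sphere is homogeneous, and either it is neutrally buoyant or gravity is absent. For constant $\xi$ and $\omega$, Newton's laws then read $F=M=0$. When $b$ is given, we can only impose
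\begin{equation}\label{eq:free}
F_3=0,\qquad M=0,
\end{equation}
and we define the lift by $L(b):=F_1$. We shall see that $F_2=0$. Hence each solution of \eqref{eq:equil} gives an exact solution of the coupled evolution problem for the fluid and the free sphere.

\subsection{Variational formulation}

We introduce the spaces
\begin{gather*}
V=\{\phi\in H^1_0(\Omega)^3:\dd\phi=0\},\qquad X=\{\phi\in V:\nabla^s\phi=0\text{ in }B\},\\
X_0=\{\phi\in X:\phi(o)\parallel e_3\},
\end{gather*}
and the form $a(u,\phi)=(\nabla u,\nabla\phi)=2(\nabla^su,\nabla^s\phi)$ on $V$. We use the Poincar\'e and Sobolev inequalities in $\Omega$ and the following standard facts; see \cite[Chapters III, IV, VI]{Galdi}.
\begin{enumerate}
\item[(a)] $|\mean{\phi}|\lesssim\eps^{-1/2}\|\nabla\phi\|$ for $\phi\in V$. Every unit vector is the value in $B$ of a field $\phi\in X$ supported in $\{r\le2\eps\}$ with $\|\nabla\phi\|\lesssim\eps^{1/2}$.
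\item[(b)] Let $g\in H^1(B)^3$ be divergence-free, and subtract from it its $L^2(B)$-projection onto rigid fields. The difference has an extension $\E g\in V$, linear in $g$ and supported in $\{r\le2\eps\}$, with $\|\nabla\E g\|\lesssim\|\nabla^sg\|_{L^2(B)}$. This follows from Korn's inequality, Bogovski\u\i's operator and scaling.
\item[(c)] For $f\in L^2(\Omega)^3$, the solution $Sf\in V$ of $a(Sf,\phi)=(f,\phi)$, $\phi\in V$, satisfies $\|Sf\|_{H^2}\lesssim\|f\|$.
\end{enumerate}

Put $\ell=-\E(Ue_3)$. The boundary conditions in \eqref{eq:NS} say that $u\in\ell+X_0$, with $\xi=\mean{U+u_3}$. The convective term is
\[
N(u):=(U-\xi)\partial_3u+(u\cdot\nabla U)e_3+(u\cdot\nabla)u ,
\]
and integration by parts gives, for $\phi\in V$,
\begin{equation}\label{eq:N}
(N(u),\phi)=-((U-\xi)u,\partial_3\phi)+(u\cdot\nabla U,\phi_3)-(u\otimes u,\nabla\phi).
\end{equation}
We test \eqref{eq:NS} with a compactly supported $\phi\in X$. The Poiseuille flow contributes $4\int_\Omega\phi_3=0$. Inside $B$ we have $N(u)=\omega\times(\omega\times y)$, which is orthogonal to all rigid fields. By density we obtain
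\begin{equation}\label{eq:force}
a(u,\phi)+\lambda(N(u),\phi)=-F\cdot\phi(o)-\tfrac12M\cdot\operatorname{curl}\phi(o)\qquad\text{for all }\phi\in X .
\end{equation}
Thus \eqref{eq:NS}--\eqref{eq:free} amounts to finding $u\in\ell+X_0$ such that
\begin{equation}\label{eq:weak}
a(u,\phi)+\lambda(N(u),\phi)=0\qquad\text{for all }\phi\in X_0 .
\end{equation}
By elliptic regularity, solutions of \eqref{eq:weak} are classical in the fluid. We set $\gamma:=|b|+\eps^{1/2}$.

\begin{proposition}[well-posedness]\label{P:wp}
If $\lambda\ge0$ is below a threshold depending only on $\delta$, then \eqref{eq:weak} has exactly one solution, and
\begin{equation}\label{eq:apriori}
\|\nabla u\|\lesssim\gamma\eps^{3/2},\qquad|\xi|\lesssim1 .
\end{equation}
Moreover $F_2=0$, and $L$ is an odd function of $b$.
\end{proposition}

\begin{proof}
By (b), $\|\nabla\ell\|\lesssim\gamma\eps^{3/2}$. By (a), $|\xi|\lesssim1+\eps^{-1/2}\|\nabla u\|$. We take $\phi=u-\ell$ in \eqref{eq:weak}. Since $(N(u),u)=(u\cdot\nabla U,u_3)$, formula \eqref{eq:N} yields
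\[
\|\nabla u\|^2\lesssim\|\nabla u\|\,\|\nabla\ell\|+\lambda\|\nabla u\|^2\big(1+\eps^{-1/2}\|\nabla\ell\|\big).
\]
For small $\lambda$, every solution therefore satisfies \eqref{eq:apriori}. On a ball of radius $O(\eps^{3/2})$ in $V$, the map $N$ is Lipschitz into $V'$, uniformly in $\eps$. Existence and uniqueness follow from the contraction principle. By uniqueness, $u$ is invariant under the reflection $x_2\mapsto-x_2$, so $F_2=0$. The rotation by $\pi$ about the axis gives $L(-b)=-L(b)$.
\end{proof}

From now on $\lambda$ is below this threshold, which we decrease when needed.

\section{Lift as a function of geometry}\label{S:lift}

\subsection{Equivalent form of $L(b)$}

Let $z\in X$ be the solution of the {\it adjoint problem}
\begin{equation}\label{eq:adjoint}
a(z,\phi)=\phi_1(o)\qquad\text{for all }\phi\in X,
\end{equation}
and let $m:=z_1(o)=\|\nabla z\|^2$. Fact (a) shows that $m\simeq\eps^{-1}$. We denote by $u^0$ the solution of \eqref{eq:weak} for $\lambda=0$.

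\begin{lemma}[bulk form of the lift]\label{L:bulk}
We have $a(u^0,\phi)=0$ for all $\phi\in X$, and
\begin{equation}\label{eq:bulk}
L(b)=-\frac\lambda m\,(N(u),z).
\end{equation}
\end{lemma}

\begin{proof}
The reflection $x_3\mapsto-x_3$, acting on vector fields, changes the sign of $Ue_3$ and hence that of $u^0$. The space $X$ is spanned by $X_0$ and by two fields equal to $e_1$ and $e_2$ in $B$. These two fields can be chosen invariant under the reflection, and are then orthogonal to $u^0$. This proves the first claim, and in particular $a(u^0,z)=0$. Since $u-u^0\in X_0$, \eqref{eq:adjoint} gives $a(u-u^0,z)=0$. We now take $\phi=z$ in \eqref{eq:force}.
\end{proof}

\subsection{Shape derivatives of $L(b)$}

\begin{proposition}[smoothness of the lift]\label{P:smooth}
The function $L$ is of class $C^\infty$, and $|L^{(j)}(b)|\le C(j,\delta)\,\lambda\eps^2$ for all $j\ge0$.
\end{proposition}

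\begin{proof}
Fix $b$. Let $\Psi_t$ be the flow of a smooth divergence-free field that equals $e_1$ for $r\le\delta/2$ and has compact support in $\{r<\delta\}$. For small $t$, the map $\Psi_t$ preserves volume and is the translation by $te_1$ on $\{r\le2\eps\}$. The Piola transform $\phi\mapsto(D\Psi_t\,\phi)\circ\Psi_t^{-1}$ therefore carries $V,X,X_0$ onto the corresponding spaces for $b+t$.

We pull \eqref{eq:weak}, \eqref{eq:adjoint} and \eqref{eq:bulk} back to the position $b$. The coefficients of all the integrals are smooth in $t$, with bounds independent of $\eps$. The functionals $\phi\mapsto\phi_1(o)$ on $X$ and $\phi\mapsto\mean{\phi_3}$ on $V$ do not depend on $t$ and have norm $O(\eps^{-1/2})$. The field $\ell$ becomes affine in $t$, with derivative $O(\eps^{3/2})$ in $V$.

It follows that $\eps^{-3/2}(u-\ell)$ solves a quadratic equation in $X_0$ whose coefficients have $t$-derivatives bounded independently of $\eps$. Its linearization is uniformly coercive for small $\lambda$. By the implicit function theorem, $u$ is smooth in $t$ and all its derivatives are $O(\eps^{3/2})$ in $V$. Likewise, those of $z$ are $O(\eps^{-1/2})$ in $V$, and those of $m$ are $O(\eps^{-1})$. We conclude by differentiating \eqref{eq:bulk}.
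\end{proof}

\subsection{Case $\eps\to0$: the limiting lift}

The Stokeslet and the stresslet
\[
w_\infty=\frac1{8\pi}\Big(\frac{e_1}r+\frac{y_1y}{r^3}\Big),\qquad s_\infty=\frac3{4\pi}\frac{y_1y_3\,y}{r^5}
\]
solve the Stokes equations in $\R^3$ with the forces $e_1\delta_o$ and $-(e_3\partial_1+e_1\partial_3)\delta_o$, where $\delta_o$ is the Dirac mass. We also need the classical flows past a sphere \cite{KimKarrila},
\[
w_\eps=\begin{cases}(1+\frac{\eps^2}6\Delta)w_\infty,&r>\eps,\\ \frac1{6\pi\eps}e_1,&r\le\eps,\end{cases}
\qquad
s_\eps=\begin{cases}\eps^3(1+\frac{\eps^2}{10}\Delta)s_\infty,&r>\eps,\\ \frac3{20\pi}(y_3,0,y_1),&r\le\eps.\end{cases}
\]
They are continuous, divergence-free, and solve the homogeneous Stokes equations outside $B$. In the first flow the sphere transmits the force $e_1$ to the fluid, and in the second no force. It transmits no torque in either. With $\vartheta=\min\{1,\eps^2/r^2\}$ we have
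\begin{equation}\label{eq:diff}
|s_\eps-\eps^3s_\infty|\lesssim\eps^3r^{-2}\vartheta,\qquad|w_\eps-w_\infty|+r|\nabla(w_\eps-w_\infty)|\lesssim r^{-1}\vartheta .
\end{equation}

Let $\chi$ be a smooth radial cutoff, equal to $1$ near $\{r\le\delta/4\}$ and to $0$ near $\{r\ge\delta/2\}$. For each of the four fields $g$ above, we obtain a divergence-free field $g^\flat$ by subtracting from $\chi g$ Bogovski\u\i's correction in the annulus $\delta/4<r<\delta/2$. By averaging, we choose the correction to commute with $y\mapsto-y$. Then $w_\infty^\flat,w_\eps^\flat$ are even in $y$, the fields $s_\infty^\flat,s_\eps^\flat$ are odd, and \eqref{eq:diff} persists.

The Stokeslet and the stresslet of the pipe are
\[
w=w_\infty^\flat+w^\sharp,\qquad s=s_\infty^\flat+s^\sharp .
\]
Here $w^\sharp,s^\sharp\in V$ are the Stokes flows whose forces, smooth and supported in the annulus, cancel the errors made by the cutoff. They are bounded in $V$ and in $C^1(\{r\le\delta/2\})$, and they depend continuously on $b$ in these norms.

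The linearized convection operator and its adjoint are
\[
\B\phi=(U-U(o))\partial_3\phi+(\phi\cdot\nabla U)e_3,\qquad\B^*\phi=-(U-U(o))\partial_3\phi+\phi_3\nabla U .
\]
We split $\B^*=\B_1^*+\B_2^*$ according to $U-U(o)=-2by_1-(y_1^2+y_2^2)$. The operator $\B_1^*$ preserves parity, so $s_\infty^\flat\cdot\B_1^*w_\infty^\flat$ is odd. We may therefore define
\begin{equation}\label{eq:J}
J(b):=-\pv\int_\Omega s\cdot\B^*w=-(s_\infty^\flat,\B_2^*w_\infty^\flat)-(s_\infty^\flat,\B^*w^\sharp)-(s^\sharp,\B^*w).
\end{equation}
The principal value can be taken over any family of balls or slabs that are symmetric about $o$. The three integrals on the right converge absolutely. Hence $J$ is continuous on $(-1,1)$, and it does not depend on $\chi$ or $\delta$.

\begin{lemma}[duality estimate]\label{L:dual}
Let $e\in V$ satisfy $|a(e,\phi)|\le R\|\nabla\phi\|$ for all $\phi\in X$. Then
\[
\|\nabla e\|\lesssim R+\|\nabla^se\|_{L^2(B)},\qquad\|e\|\lesssim R+\eps\|\nabla^se\|_{L^2(B)} .
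\]
\end{lemma}

\begin{proof}
The first bound follows by taking $\phi=e-\E e$. For the second, let $\zeta=Se$. By (b) and (c), $\|\nabla\E\zeta\|\lesssim\eps\|\nabla\zeta\|_{L^6}\lesssim\eps\|e\|$. Consequently
\[
\|e\|^2=a(e,\zeta-\E\zeta)+a(e,\E\zeta)\lesssim(R+\eps\|\nabla e\|)\|e\| .\qedhere
\]
\end{proof}

\begin{lemma}[approximation of $u$ and $z$]\label{L:approx}
Let $\kappa=20\pi b/3$ and $\eta=\eps^{1/2}+\lambda|b|$. Then
\[
z=w_\eps^\flat+w^\sharp+\rho_z,\qquad u=\kappa(s_\eps^\flat+\eps^3s^\sharp)+\rho_u,
\]
where $\|\nabla\rho_z\|\lesssim\eps^{3/2}$, $\|\nabla\rho_u\|\lesssim\eps^{5/2}$ and $\|\rho_u\|\lesssim\eps^3\eta$.
\end{lemma}

\begin{proof}
We treat the adjoint flow, the Stokes flow and the inertial correction in turn.

\step{1}{Estimate of $\rho_z$.} In the annulus, $w_\eps-w_\infty$ and its derivatives are $O(\eps^2)$. Hence $a(w_\eps^\flat+w^\sharp,\phi)=\phi_1(o)+O(\eps^2)\|\nabla\phi\|$ for $\phi\in X$. In $B$ we have $\nabla^s\rho_z=-\nabla^sw^\sharp=O(1)$. Lemma \ref{L:dual} gives $\|\nabla\rho_z\|\lesssim\eps^{3/2}$.

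\step{2}{Stokes flow.} Let $u^a=\kappa(s_\eps^\flat+\eps^3s^\sharp)$ and $e=u^0-u^a$. As in Step 1, $a(u^a,\phi)=O(\eps^5)\|\nabla\phi\|$ for $\phi\in X$. By Lemma \ref{L:bulk}, the same holds for $e$. In $B$,
\[
Ue_3+\kappa s_\eps=U(o)e_3+b\,e_2\times y-(y_1^2+y_2^2)e_3 ,
\]
so $\nabla^se=O(\eps)$ there. Lemma \ref{L:dual} gives $\|\nabla e\|\lesssim\eps^{5/2}$ and $\|e\|\lesssim\eps^{7/2}$. Since $\|u^a\|\lesssim|b|\eps^{5/2}$, we also get $\|u^0\|\lesssim\gamma\eps^{5/2}$.

\step{3}{Inertial correction in the energy norm.} The field $u^1=u-u^0\in X_0$ satisfies $a(u^1,\phi)=-\lambda(N(u),\phi)$ for $\phi\in X_0$. By \eqref{eq:N} and \eqref{eq:apriori},
\[
\|N(u)\|_{V'}\lesssim\|u\|+\|\nabla u\|^2\lesssim\gamma\eps^{5/2}+\|\nabla u^1\| .
\]
For small $\lambda$ we deduce $\|\nabla u^1\|\lesssim\lambda\gamma\eps^{5/2}$ and $\|N(u)\|_{V'}\lesssim\gamma\eps^{5/2}$.

\step{4}{Inertial correction in $L^2$.} Let $\zeta=Su^1$. Since $H^2\subset L^\infty$, facts (a)--(c) provide $\zeta'\in V$ with $\zeta-\zeta'\in X_0$ and $\|\nabla\zeta'\|\lesssim\eps^{1/2}\|u^1\|$. By Step 3,
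\[
\|u^1\|^2=a(u^1,\zeta')-\lambda(N(u),\zeta-\zeta')\lesssim\lambda\gamma\eps^3\|u^1\|+\lambda|(N(u),\zeta)| .
\]
We insert $u=u^a+e+u^1$ in the first two terms of \eqref{eq:N}. We have $\|s_\eps^\flat\|_{L^{6/5}}\lesssim\eps^3$, and $\zeta,\nabla\zeta$ are bounded by $C\|u^1\|$ in $L^2\cap L^6$. Therefore
\[
|(N(u),\zeta)|\lesssim\big(|b|\eps^3+\eps^{7/2}+\|u^1\|+\|\nabla u\|^2\big)\|u^1\| .
\]
For small $\lambda$ this gives $\|u^1\|\lesssim\lambda\gamma\eps^3$. Since $\rho_u=e+u^1$, the proof is complete.
\end{proof}

\begin{theorem}[expansion of the lift]\label{T:exp}
We have
\begin{equation}\label{eq:exp}
\big|L(b)-40\pi^2\lambda\eps^4\,bJ(b)\big|\lesssim\lambda\eps^4\big(\eps^{1/2}+\lambda|b|\big).
\end{equation}
\end{theorem}

\begin{proof}
We write $(N(u),z)=I+II+III$, where
\[
I=(\xi-U(o))(u,\partial_3z),\qquad II=-(u\otimes u,\nabla z),\qquad III=(u,\B^*z).
\]
Recall that $\|u\|\lesssim\eps^{5/2}$, $\|\nabla u\|\lesssim\eps^{3/2}$ and $\|\nabla z\|\lesssim\eps^{-1/2}$.

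\step{1}{Estimate of $I$.} Since $\mean{s_\eps}=0$, Lemma \ref{L:approx} and (a) give $|\mean{u}|\lesssim\eps^2$. Hence $|\xi-U(o)|\lesssim\eps^2$ and $|I|\lesssim\eps^4$.

\step{2}{Estimate of $II$.} We have $\|u\|_{L^4}^2\lesssim\|u\|^{1/2}\|\nabla u\|^{3/2}\lesssim\eps^{7/2}$. Replacing $z$ by $w_\eps^\flat$ thus costs $O(\eps^{7/2})$. Replacing next both factors $u$ by $\kappa s_\eps^\flat$ costs $O(\eps^{3/2}\eps^{5/2}\eps^{-1/2})$. The remaining integrand is odd, so $|II|\lesssim\eps^{7/2}$.

\step{3}{Estimate of $III$.} Since $|U-U(o)|\lesssim r$, we have $|\B^*w_\eps^\flat|\lesssim r^{-1}$ and hence $\|\B^*z\|\lesssim1$. Discarding $\rho_u$ and then $\rho_z$ gives
\[
III=\kappa\big(s_\eps^\flat+\eps^3s^\sharp,\,\B^*(w_\eps^\flat+w^\sharp)\big)+O(\eps^3\eta).
\]
The term $(s_\eps^\flat,\B_1^*w_\eps^\flat)$ vanishes by parity. The other terms correspond to those in \eqref{eq:J}. By \eqref{eq:diff}, replacing $s_\eps,w_\eps$ by $\eps^3s_\infty,w_\infty$ in them costs at most $C\eps^3\int_{r<1}r^{-2}\vartheta\,dy\lesssim\eps^4$. Thus $III=-\kappa\eps^3J(b)+O(\eps^3\eta)$.

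\medskip
Finally, Lemma \ref{L:approx} gives $m=\mean{z_1}=(6\pi\eps)^{-1}+O(1)$. Inserting these estimates in \eqref{eq:bulk} proves \eqref{eq:exp}.
\end{proof}

\section{Sign of the limiting lift}\label{S:sign}

\subsection{Case $b=0$: the axis}

We denote by $I_n$ and $K_n$ the modified Bessel functions.

\begin{proposition}[sign on the axis]\label{P:axis}
We have $J(0)>0$.
\end{proposition}

\begin{proof}
We take the Fourier transform in $x_3$, with wavenumber $k>0$. Let $\theta$ be the polar angle of $x'=(x_1,x_2)$ and let $t=k|x'|\in(0,k)$.

\step{1}{Fourier modes.} A triple $(\alpha,\beta,h)$ of functions of $t$ stands for the field
\[
(\alpha+\beta\cos2\theta,\ \beta\sin2\theta,\ ih\cos\theta).
\]
Put $\Delta_n=\partial_t^2+t^{-1}\partial_t-n^2t^{-2}-1$. For a pressure $p(t)\cos\theta$, the rescaled homogeneous Stokes equations are
\[
2\Delta_0\alpha=p'+p/t,\qquad2\Delta_2\beta=p'-p/t,\qquad\Delta_1h=p,\qquad\alpha'+\beta'+2\beta/t=h .
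\]
We call $Z=(Z_0,Z_1)$ a {\it Bessel pair} if $Z_0'=Z_1$ and $(tZ_1)'=tZ_0$. These pairs are spanned by $\mathsf I=(I_0,I_1)$ and $\mathsf K=(K_0,-K_1)$. Each pair gives three solutions, with pressures $0$, $0$ and $4Z_1$:
\[
S_a[Z]=(Z_0,0,Z_1),\qquad S_b[Z]=(0,Z_0-2Z_1/t,Z_1),\qquad S_c[Z]=(tZ_1,tZ_1,2tZ_0+2Z_1).
\]
With $E=tK_1/2$, derivatives taken in the rescaled variables, and $\partial_3=i$, we have
\begin{align*}
2\pi\widehat w_\infty&=K_0e_1+\nabla\partial_1E=\tfrac12S_a[\mathsf K]-\tfrac14S_c[\mathsf K],\\
2\pi\widehat s_\infty&=-k\big(e_3\partial_1K_0+iK_0e_1+2i\nabla\partial_1E\big)=\tfrac{ik}2S_c[\mathsf K].
\end{align*}
We add regular solutions so as to meet the wall condition. This gives $2\pi\widehat s=-ik\mathcal X$ and $2\pi\widehat w=\mathcal Y$, where
\[
\mathcal X=S_a[A]+S_b[B]+S_c[C],\qquad\mathcal Y=S_a[\widetilde A]+S_b[\widetilde B]+S_c[\widetilde C],\qquad\mathcal X(k)=\mathcal Y(k)=0 .
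\]
The coefficients of $\mathsf K$ are $0,0,-\frac12$ in the pairs $A,B,C$, and $\frac12,0,-\frac14$ in $\widetilde A,\widetilde B,\widetilde C$. Step 3 shows that such pairs exist. They represent $\widehat s$ and $\widehat w$ because the Dirichlet problem with $k\ne0$ has a unique regular solution.

For $\mathcal X=(\alpha,\beta,h)$ we find $-2\pi\widehat{\B s}=(t^2\alpha,\,t^2\beta,\,t^2h-2t(\alpha+\beta))$. Writing $\mathcal Y=(\widetilde\alpha,\widetilde\beta,\widetilde h)$, Parseval's identity in $x_3$ gives
\begin{equation}\label{eq:J0}
J(0)=\frac1{4\pi^2}\int_0^\infty\frac{j(k)}{k^2}\,dk,\qquad j(k)=\int_0^kq(\mathcal X,\mathcal Y)\,dt,
\end{equation}
where
\[
q(\mathcal X,\mathcal Y)=t^3(2\alpha\widetilde\alpha+2\beta\widetilde\beta+h\widetilde h)-2t^2(\alpha+\beta)\widetilde h .
\]
Fubini's theorem applies here. Indeed, near the axis the product of the norms of $s(x',\cdot)$ and $\B^*w(x',\cdot)$ in $L^2(\R)$ is $O(|x'|^{-1})$.

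\step{2}{Integration in $t$.} Let $Z,W$ be Bessel pairs. The derivative of
\[
c_{00}Z_0W_0+c_{01}Z_0W_1+c_{10}Z_1W_0+c_{11}Z_1W_1
\]
has the same form, with the four coefficients
\[
c_{00}'+c_{01}+c_{10},\quad c_{01}'-\frac{c_{01}}t+c_{00}+c_{11},\quad c_{10}'-\frac{c_{10}}t+c_{00}+c_{11},\quad c_{11}'-\frac{2c_{11}}t+c_{01}+c_{10}.
\]
With this rule one checks that row $\mu\nu$ of the following table is a primitive of $6\,q(S_\mu[Z],S_\nu[W])$.
\[
\begin{array}{ccccc}
\toprule
\mu\nu&c_{00}&c_{01}&c_{10}&c_{11}\\
\midrule
aa&t^4&t^3&7t^3&-t^4-14t^2\\
ab&-t^4&-t^3&5t^3&t^4-10t^2\\
ac&-2t^4&-14t^3&-2t^3&14t^4+4t^2\\
ba&-t^4-12t^2&-t^3+12t&5t^3+12t&t^4+2t^2\\
bb&t^4-36t^2&t^3+36t&7t^3+36t&-t^4-2t^2\\
bc&2t^4-24t^2&-34t^3+24t&2t^3+24t&10t^4+68t^2\\
ca&6t^4&-12t^3&-12t^3&6t^4+24t^2\\
cb&10t^4&-20t^3&-20t^3&2t^4+40t^2\\
cc&-12t^4&18t^5+24t^3&6t^5+24t^3&-36t^4-48t^2\\
\bottomrule
\end{array}
\]
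Let $6Q(t)$ be the sum of the nine primitives for $\mathcal X$ and $\mathcal Y$. As $t\to0$, the rows $ca$ and $cc$ each contribute $-1$ to $Q$. The rows $ba$ and $bc$ contribute $-B_0(0)$ and $B_0(0)$, and the other rows contribute zero. Hence $j(k)=2+Q(k)$.

\step{3}{Values at the wall.} All functions are now evaluated at $t=k$. The condition $\mathcal X(k)=0$ reads
\[
A_0=-kC_1,\qquad B_0=-kC_1+\frac{2B_1}k,\qquad C_0=-\frac{A_1+B_1+2C_1}{2k},
\]
and the same relations hold for $\mathcal Y$. Substituting them in the table gives
\begin{equation}\label{eq:Q}
6Q(k)=\begin{pmatrix}\widetilde A_1\\ \widetilde B_1\\ \widetilde C_1\end{pmatrix}^{\!T}
\begin{pmatrix}
-k^4-10k^2&k^4+36&3k^4-6k^2\\
k^4-2k^2&-k^4+12k^2+12&-k^4+6k^2\\
k^4-12k^2&-3k^4+24k^2+72&-12k^4-156k^2
\end{pmatrix}
\begin{pmatrix}A_1\\B_1\\C_1\end{pmatrix}.
\end{equation}
The coefficient of $\mathsf K$ in a pair $Z$ equals $k(Z_0I_1-Z_1I_0)$. This gives three linear equations for $(A_1,B_1,C_1)$, and three for $(\widetilde A_1,\widetilde B_1,\widetilde C_1)$. Put $\tau=kI_1/I_2$, so that $I_0=(1+2\tau/k^2)I_2$, and
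\[
D=k^4+k^2(5\tau-\tau^2)+6\tau^2-\tau^3 .
\]
Step 4 shows that $D>0$. The solutions are
\begin{align*}
(A_1,B_1,C_1)&=\frac k{2DI_2}\big(-k^2\tau,\ -\tau(k^2+2\tau),\ k^2+2\tau\big),\\
(\widetilde A_1,\widetilde B_1,\widetilde C_1)&=\frac k{4DI_2}\big(\tau^2-k^2\tau-2k^2-6\tau,\ -\tau(k^2+3\tau),\ k^2+3\tau\big).
\end{align*}
Inserting them in \eqref{eq:Q}, we arrive at
\begin{equation}\label{eq:j}
j(k)=2-\frac{k^4P}{24D^2I_2^2},\qquad P=(9k^2+16\tau+72)D+4\tau^2\big[k^2(\tau^2-7\tau+13)-5\tau^2+6\tau\big].
\end{equation}

\step{4}{A polynomial inequality.} Let $\sigma=\tau-4=kI_3/I_2>0$, and define $\nu$ by $k^2=\sigma^2+\nu\sigma$. Then $5<\nu<6$. This is a known bound \cite{Amos}, which can be checked as follows. We have $k\sigma'=k^2-\sigma^2-4\sigma$ and $\sigma=k^2/6-k^4/288+O(k^6)$. Hence $f_n=k^2-\sigma^2-n\sigma$ satisfies $f_5>0>f_6$ for small $k$. These signs persist, because $kf_5'=5\sigma>0$ at a zero of $f_5$ and $kf_6'=-2\sigma^2<0$ at a zero of $f_6$.

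In the variables $\sigma$ and $\nu$,
\begin{align*}
D={}&32+4\nu\sigma+(\nu^2-3\nu-2)\sigma^2+(\nu-4)\sigma^3>0,\\
P={}&768+(896\nu-3456)\sigma+(172\nu^2-248\nu-1552)\sigma^2\\
&+(9\nu^3-11\nu^2+206\nu-776)\sigma^3+(18\nu^2-11\nu-2)\sigma^4+13\nu\sigma^5+4\sigma^6 .
\end{align*}
We claim that
\begin{equation}\label{eq:poly}
P\le\tfrac3{16}(4+k^2)D^2 .
\end{equation}
The right-hand side is a polynomial in $\sigma$ and $\nu-5$ with nonnegative coefficients. Dropping terms and rounding down, we bound it below by $G_0+(\nu-5)G_1$, where $G_0$ and $G_1$ are the polynomials in $\sigma$ given in the next table.
\[
\begin{array}{lrrrrrrr}
\toprule
&1&\sigma&\sigma^2&\sigma^3&\sigma^4&\sigma^5&\sigma^6\\
\midrule
G_0&768&1920&2076&1383&609&181&35\\
G_1&0&384&936&1095&0&0&0\\
P|_{\nu=5}&768&1024&1508&1104&393&65&4\\
P|_{\nu=6}&768&1920&3152&2008&580&78&4\\
\bottomrule
\end{array}
\]
Since $P$ is convex in $\nu\in[5,6]$, it is enough to compare at the two endpoints. We see that $G_0\ge P|_{\nu=5}$ coefficient by coefficient, and that
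\[
G_0+G_1-P|_{\nu=6}\ge\sigma(384-140\sigma+470\sigma^2)\ge0 .
\]
This proves \eqref{eq:poly}.

\step{5}{Integration in $k$.} The series $8I_2/k^2=1+k^2/12+k^4/384+\dots$ has positive coefficients. Therefore
\[
(8I_2/k^2)^2\ge g(k):=1+\frac{k^2}6+c^2k^4,\qquad c=\frac{\sqrt7}{24}.
\]
By \eqref{eq:j} and \eqref{eq:poly},
\[
\frac{j(k)}{k^2}\ge\frac2{k^2}\Big(1-\frac{1+k^2/4}{g(k)}\Big)=\frac{2c^2k^2-1/6}{g(k)} .
\]
The substitution $k\mapsto1/(ck)$ shows that $c\int_0^\infty k^2g^{-1}dk=\int_0^\infty g^{-1}dk$. Returning to \eqref{eq:J0}, we conclude that
\[
4\pi^2J(0)\ge\Big(2c-\frac16\Big)\int_0^\infty\frac{dk}{g}=\frac{\sqrt7-2}{12}\int_0^\infty\frac{dk}g>0 .\qedhere
\]
\end{proof}

\begin{remark}[competition of scales]
Formula \eqref{eq:j} gives $j(k)=-k^4/72+O(k^6)$ as $k\to0$, and $j(k)\to2$ as $k\to\infty$. Thus $j$ changes sign, and the integration in Step 5 is essential.
\end{remark}

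\subsection{Case $b\to1$: the wall}

\begin{proposition}[sign near the wall]\label{P:wall}
We have $\displaystyle\lim_{b\to1}J(b)=-\frac{11}{192\pi}$.
\end{proposition}

\begin{proof}
Let $d=1-b$ and change variables by $x=o+dy$. The pipe becomes a cylinder $\Omega_d$ of radius $1/d$, which increases to the half-space $\Omega_0=\{y_1<1\}$ as $d\downarrow0$. The fields $w_d=d\,w$ and $s_d=d^2s$ are the Stokeslet and the stresslet of $\Omega_d$, with pole at the origin. The integral \eqref{eq:J} keeps its form, with $U-U(o)$ replaced by
\[
U_d=-2by_1-d(y_1^2+y_2^2).
\]
In $\Omega_d$ we have $|\nabla U_d|\le2$ and $|U_d|\le\min\{2|y|,1/d\}$. The constants below are independent of $d$.

\step{1}{Convergence on bounded sets.} We use a fixed cutoff in the variable $y$. Then $w_d^\sharp$ and $s_d^\sharp$ are Stokes flows in $\Omega_d$ with fixed smooth forces of compact support. They are the $a$-orthogonal projections of the half-space solutions onto an increasing family of subspaces with dense union. Hence they converge to those solutions in the Dirichlet norm, in $L^6$, and in $C^1$ near the pole. Since $U_d\to-2y_1$ locally in $C^1$, the contribution of each ball $\{|y|<R\}$ to \eqref{eq:J} converges.

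\step{2}{Uniform decay.} Let $4\le R\le4/d$. Given a smooth tensor field $\Sigma$ with compact support in $\Omega_d\cap\{|y|>R\}$, let $\zeta$ be the Stokes flow in $\Omega_d$ defined by $a(\zeta,\phi)=(\Sigma,\nabla\phi)$. By reciprocity,
\[
(\Sigma,\nabla w_d)=\zeta_1(0),\qquad(\Sigma,\nabla s_d)=(\partial_1\zeta_3+\partial_3\zeta_1)(0).
\]
After rescaling by $R$, the wall is uniformly smooth. Local regularity for the homogeneous Stokes equations \cite[Chapter IV]{Galdi} gives
\[
|\nabla\zeta|\lesssim R^{-3/2}\|\nabla\zeta\|\le R^{-3/2}\|\Sigma\|\qquad\text{in }\Omega_d\cap\{|y|<R/2\}.
\]
Since $\zeta$ vanishes at $e_1$, the same bound holds for $|\zeta(0)|$. We infer that $\nabla w_d$ and $\nabla s_d$ are $O(R^{-3/2})$ in $L^2(|y|>R)$.

We extend both fields by zero and apply Sobolev's inequality outside a ball. It shows that $w_d$ and $s_d$ are $O(R^{-1/2})$ in $L^2(R<|y|<2R)$. This shell therefore contributes $O(R^{-1})$ to the integral of $|s_d\cdot\B^*w_d|$. The region $|y|>4/d$ lies in $\{|y_3|>2/d\}$, where Poincar\'e's inequality on cross-sections bounds its contribution by $Cd^{-2}d^3$. Summing over dyadic shells and using Step 1, we see that $J(b)$ converges to the integral \eqref{eq:J} for the half-space.

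\step{3}{The half-space.} Let $t=1-y_1$ be the distance to the wall. The shear flow is $2(t-1)e_3$. We change the sign of both $w$ and $s$, so that they refer to the direction of increasing $t$, and take the Fourier transform in $(y_2,y_3)$. Let $\mathbf k=(k_2,k_3)$ be the wavevector and $k=|\mathbf k|$.

For a force $f$, the normal velocity solves $(\partial_t^2-k^2)^2\widehat v=k^2\widehat f_t+\partial_t(i\mathbf k\cdot\widehat f_\parallel)$, with $\widehat v=\widehat v'=0$ at $t=0$. The normal components of $\widehat w$ and $\widehat s$ are therefore $k^2G$ and $-ik_3H$, where
\begin{align*}
4k^3G&=(1+k|t-1|)e^{-k|t-1|}-\big(1+k(t+1)+2k^2t\big)e^{-k(t+1)},\\
2H&=|t-1|e^{-k|t-1|}-(1-t+2kt)e^{-k(t+1)} .
\end{align*}
The tangential part of $\widehat w$ is $i\mathbf kG'$. For $t\ne1$, Parseval's identity and $\dd s=0$ give
\begin{align*}
\int_{\R^2}s\cdot\B^*w\,dy_2\,dy_3&=\frac1{2\pi}\int_0^\infty k^3\big[(t-1)(k^2GH+G'H')-G'H\big]dk\\
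&=\Phi'(t)-\frac1{8\pi}(t-1)\varphi(t),
\end{align*}
where
\[
\Phi=\frac1{2\pi}\int_0^\infty k^3G\big((t-1)H'-H\big)dk,\qquad\varphi=\int_0^\infty4k^3G(H''-k^2H)\,dk .
\]
The function $\Phi$ vanishes at $t=0$ and at infinity. Its two limits at $t=1$ agree, because its free-space part is even in $t-1$ and the rest is continuous. Hence $\Phi'$ does not contribute to the principal value.

For $t\neq1$ we have $H''-k^2H=k\big((2k-1)e^{-k(t+1)}-e^{-k|t-1|}\big)$. Integration in $k$ gives $\varphi=\varphi_1+\varphi_2$, with
\begin{gather*}
\varphi_1=\frac t2+\frac54\quad\text{for }t<1,\qquad\varphi_1=\frac5{2t^3}-\frac3{4t^4}\quad\text{for }t>1,\\
\varphi_2=-\frac1{2(t-1)^2}+\frac1{2(t+1)^2}-\frac1{2(t+1)^3}-\frac{15}{4(t+1)^4}+\frac3{(t+1)^5}.
\end{gather*}
The limit of $J(b)$ is thus
\[
\frac1{8\pi}\pv\int_0^\infty(t-1)(\varphi_1+\varphi_2)\,dt=\frac1{8\pi}\Big(-\frac{17}{24}+\frac98-\frac78\Big)=-\frac{11}{192\pi}.\qedhere
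\]
\end{proof}

\section{Solvability}\label{S:solv}

We can now solve the equilibrium equation. The expansion \eqref{eq:exp} gives no sign when $b\lesssim\eps^{1/2}$, and we use the shape derivatives to cover this range.

\begin{theorem}[Segr\'e--Silberberg effect]\label{T:main}
There exist $0<b_1<b_2<1$ and $\eps_0,\lambda_0>0$ such that, for all $0<\eps\le\eps_0$ and $0<\lambda\le\lambda_0$, the lift is well defined and smooth on $[0,b_2]$ and has the following properties.
\begin{enumerate}
\item[(i)] $L(0)=0$, $L'(0)>0$, and $L(b)>0$ for $0<b\le b_1$.
\item[(ii)] $L(b_2)<0$.
\item[(iii)] There is $b_*\in(b_1,b_2)$ such that \eqref{eq:NS} has a solution with $b=b_*$ and $F=M=0$. Thus a free sphere can move steadily along any line of the cylinder $x_1^2+x_2^2=b_*^2$.
\end{enumerate}
As $(\eps,\lambda)\to(0,0)$, the distance from $b_*$ to the zero set of $J$ tends to zero.
\end{theorem}

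\begin{proof}
By Propositions \ref{P:axis} and \ref{P:wall} and the continuity of $J$, we can choose $0<b_1<b_2<1$ such that $J\ge J(0)/2>0$ on $[0,b_1]$ and $J(b_2)<0$. We fix $\delta=1-b_2$. Then (ii) follows from Theorem \ref{T:exp} for small $\eps$ and $\lambda$.

To prove (i), let $h=\eps^{1/4}$, which we may assume smaller than $b_1$. For $h\le b\le b_1$, Theorem \ref{T:exp} gives
\[
L(b)\ge\lambda\eps^4b\,\big(20\pi^2J(0)-C(\eps^{1/4}+\lambda)\big)>0 .
\]
On $[0,h]$ we consider $R(b)=L(b)-40\pi^2\lambda\eps^4J(0)b$ and use the interpolation inequality
\[
\max|R'|\le C\big(h^{-1}\max|R|+h^9\max|R^{(10)}|\big).
\]
Theorem \ref{T:exp} bounds the first term and Proposition \ref{P:smooth} bounds the second. We obtain
\[
\max_{[0,h]}|R'|\le C\lambda\eps^4\Big(\max_{[0,h]}|J-J(0)|+\eps^{1/4}+\lambda\Big).
\]
Hence $L'>0$ on $[0,h]$ for small $\eps$ and $\lambda$. Since $L$ is odd, $L(0)=0$, and (i) follows.

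The function $L$ is continuous, so (i) and (ii) provide a zero $b_*\in(b_1,b_2)$. Proposition \ref{P:wp} and \eqref{eq:free} then give $F=M=0$. Rotating this solution about the axis proves (iii). Finally, \eqref{eq:exp} implies $|J(b_*)|\le C(\eps^{1/2}+\lambda)$, which proves the last claim.
\end{proof}

\section{Conclusions}

We have shown that a small free sphere in pipe flow at small Reynolds number has a circle of equilibrium positions strictly between the axis and the wall. The axis is also an equilibrium, but the lift drives the sphere away from it. These statements concern exact solutions of the Navier--Stokes equations, and they come with an error estimate for the classical leading-order lift.

Some questions are left open. The thresholds $\eps_0$ and $\lambda_0$ are not explicit. We have not proved that the equilibrium radius is unique, nor that it is close to the observed value $0.6$; both would require information on $J$ between its two endpoints. Our results give the direction of the steady lift, and do not address convergence to the annulus in the time-dependent problem.

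\end{document}
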